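\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbD}{{\mathbb{D}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\jap}[1]{\langle #1 \rangle}
\newcommand{\ac}{{\mathrm{ac}}}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dom}{dom}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Absence of Localization]{Absence of Localization for Dirac Operators on the Hyperbolic Plane}
\author{Claude}
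\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the massless Dirac operator on the hyperbolic plane with a bounded stationary potential has absolutely continuous spectrum filling the real line, however strong the disorder. The spectrum is purely absolutely continuous for a class of Anderson models and for all smooth periodic potentials and metrics. This includes the Dirac operator on the universal cover of any closed oriented Riemannian surface of genus at least two.
\end{abstract}

\maketitle

\section{Introduction} \label{s1}

Two basic questions about operators on a non-amenable covering space are whether periodic operators have absolutely continuous (a.c.) spectrum, and whether that spectrum survives disorder. On a tree both can be approached, because deleting an edge disconnects the space and gives a recursion for the $m$-functions. This recursion is behind the absence of singular continuous spectrum for periodic Jacobi matrices~\cite{ABS}, the Floquet formula of Banks et al.~\cite{BBGSS} in its periodic and random versions, and the delocalization theorems of \cite{AL, AW, DS, Klein}. In this note we pass from the universal cover of a finite graph to the universal cover of a closed surface, where there is no such recursion and no abelian Bloch theory. We answer both questions for the massless Dirac operator, at all energies and with no smallness assumption.

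Let $\bbD$ be the unit disc, with coordinate $\zeta$, Lebesgue measure $d^2\zeta$ and hyperbolic metric $\rho|d\zeta|$, $\rho=2/(1-|\zeta|^2)$. The distance $d(p,q)$, balls, Lipschitz constants and the area $d\sigma=\rho^2d^2\zeta$ refer to this metric. Our \emph{coefficients} are real measurable functions $w$ and $V$ on $\bbD$ with
\begin{equation}\label{1.1}
  \Lambda^{-1}\le w\le\Lambda,\qquad |V|\le\Lambda
\end{equation}
for some finite constant $\Lambda$. Put $\lambda=w\rho$, $\calH=L^2(\bbD,\lambda\,d^2\zeta;\bbC^2)$ and
\begin{equation}\label{1.2}
  H=\frac{2}{\lambda}\begin{pmatrix}0&\partial\\-\bar\partial&0\end{pmatrix}+V
\end{equation}
Up to unitary equivalence, this is the Dirac operator of the metric $\lambda|d\zeta|$ plus the scalar potential $V$. The metric is complete, so $H$ is self-adjoint on its maximal domain. If $g$ is a M\"obius automorphism of $\bbD$, then
\begin{equation}\label{1.3}
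  \psi\mapsto\bigl((g')^{1/2}\,\psi_1\circ g,\ \overline{(g')^{1/2}}\,\psi_2\circ g\bigr)
\end{equation}
is a unitary equivalence between the operators with coefficients $(w,V)$ and $(w\circ g,V\circ g)$. Also, $H$ commutes with \emph{time reversal}, the antiunitary map
\begin{equation}\label{1.4}
  \Theta\psi=(\bar\psi_2,-\bar\psi_1),\qquad \Theta^2=-1
\end{equation}

For a relatively compact set $B\subset\bbD$, the measure $\mu_B(S)=\Tr(1_B1_S(H)1_B)$ on $\bbR$ is locally finite. Let $\Sigma_\ac$ be the set of energies at which the a.c.\ part of $\mu_B$ has positive density for some ball $B$ of integer radius about $0$. This is an essential support for the a.c.\ spectrum of $H$.

Fix a torsion-free cocompact Fuchsian group $\Gamma$, with an open convex fundamental polygon $F$. We call random coefficients \emph{stationary} if they obey \eqref{1.1} and their joint law is $\Gamma$-invariant. Our main result is

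\begin{theorem} \label{T1.1}
For stationary coefficients, $\bbR\setminus\Sigma_\ac$ almost surely has Lebesgue measure zero. That is, $H$ has a.c.\ spectrum in every set of energies of positive measure.
\end{theorem}

No independence is assumed, and $\Lambda$ is arbitrary. For Anderson models on graphs with cycles, a.c.\ spectrum has recently been obtained on hyperbolic square lattices~\cite{BO} and, at weak disorder, on $\mathbb{Z}^d$ with $d\ge3$~\cite{OAI}. Like the models on trees, these are localized when the disorder is large~\cite{AM}. By contrast, physicists predict that a single two-dimensional Dirac cone cannot be localized by a scalar potential of any strength~\cite{BTBB, NKR}. Sadel and Schulz-Baldes~\cite{SSB} proved a quasi-one-dimensional analog, for an odd number of channels. Theorem \ref{T1.1} proves the two-dimensional prediction in hyperbolic geometry.

We can also exclude singular spectrum in two main cases. The first is the periodic one.

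\begin{theorem} \label{T1.2}
Let $w$ and $V$ be smooth and $\Gamma$-invariant. Then the spectrum of $H$ is $\bbR$ and is purely absolutely continuous. The density of states measure, $\mu_F$, has a density which is locally bounded and almost everywhere positive.
\end{theorem}

By uniformization, this applies to the universal cover of every closed oriented Riemannian surface of genus at least two, whatever the sign of its curvature. The gaps and eigenvalues which are counted on trees in \cite{BBGSS} therefore never occur here. In Euclidean space, absolute continuity for periodic operators goes back to Thomas~\cite{Tho} (see \cite{BiSu} for Dirac operators), and the proofs use the Bloch decomposition. In the hyperbolic setting, the closest results we know are band structure theorems~\cite{MM, Sun}, absolute continuity on special Hadamard manifolds~\cite{BMP}, and, for graphs, log-H\"older continuity of the integrated density of states~\cite{Bor} and absence of eigenvalues on regular tilings~\cite{Nach}.

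The second case is an Anderson model in which each cell carries an independent random function. Let $f_0=1_F,f_1,f_2,\dots$ be real functions supported in $F$ with $\sum\|f_n\|_\infty<\infty$. Suppose that no nonzero element of $L^1(F)$ is orthogonal to all of them; for example, take suitably scaled monomials in $\Rea\zeta$ and $\Ima\zeta$. Let $\omega_{\gamma,n}$ be independent, identically distributed, bounded random variables with an absolutely continuous law.

\begin{theorem} \label{T1.3}
Let $w=1$ and $V=\sum_{\gamma\in\Gamma}\sum_{n\ge0}\omega_{\gamma,n}\,f_n\circ\gamma^{-1}$. Almost surely, the spectrum of $H$ is $\bbR$ and is purely absolutely continuous.
\end{theorem}

\begin{remark}
The symmetry \eqref{1.4} is essential: adding a constant mass to the free operator opens a gap. We prove nothing about Schr\"odinger operators or the Euclidean plane. For general stationary coefficients, we do not exclude singular spectrum embedded in the a.c.\ spectrum.
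\end{remark}

Our approach is to insert half a quantum of magnetic flux at each of two distant points and to send in a wave at one of them. Time reversal forbids reflection. If there is no a.c.\ spectrum, the wave cannot escape to infinity either, so all of it must reach the other point. Hyperbolic geometry makes that impossible. The absence of reflection is the perfectly conducting channel of Ando and Suzuura~\cite{AS}; in physics, its appearance at a half flux is known as the wormhole effect~\cite{RGF}.

In Section \ref{s2}, we prove a decay estimate valid for all stationary coefficients. Section \ref{s3} gives a formula for the transmission between the two fluxes, and Section \ref{s4} combines the two to prove Theorem \ref{T1.1}. Theorem \ref{T1.2} needs a second formula, related to the Willmore energy, and is proved in Section \ref{s5}. Section \ref{s6} proves Theorem \ref{T1.3}.

\section{Decay of the Green's Function} \label{s2}

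In this section, we show that stationarity alone makes $G(z)=(H-z)^{-1}$ decay exponentially, in the sense of the fractional moments of \cite{AM} averaged over energy. The rate is too slow to beat the growth of balls, but we will only need to sum along geodesics.

We write $z=E+i\eta$, $\Ima G=(G-G^*)/2i$, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Inner products are antilinear in the first variable. Constants may depend on $\Lambda$ and on a bounded energy interval. If $h$ is Lipschitz, $[H,h]$ is multiplication by a matrix function whose norm is at most $C$ times the hyperbolic gradient of $h$. We begin with two local estimates.

\begin{lemma} \label{L2.1}
Let $B\subset B'$ be concentric balls of radii $r$ and $r+1$.

\textup{(a)} $\|1_B(H^2+1)^{-1}\|_2\le C_r$.

\textup{(b)} There are operators $M_0,M_1,M_2$ with $\|M_j\|_2\le C_r$ such that, for every $z$, every $\psi\in L^2(B';\bbC^2)$ with $H\psi=z\psi$ in $B'$ obeys $1_B\psi=\sum_j z^jM_j\psi$.
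\end{lemma}

\begin{proof}
By \eqref{1.3}, we can center the balls at $0$. Take cutoffs $\chi_0,\chi_1,\chi_2\in C_c^\infty(B')$ with $\chi_0=1$ on $B$ and $\chi_{j+1}=1$ on the support of $\chi_j$. The operators $\chi_jG(\pm i)$ map boundedly into the Sobolev space $H^1$ of a planar disc, so they lie in the Schatten class $S_4$. So do their adjoints. With $R=G(i)$,
\[
  \chi_0R^2=(R\chi_1)\bigl(\chi_0R+[H,\chi_0]\chi_1R^2\bigr)
\]
is a product of two $S_4$ operators, which gives (a). For (b), apply
\[
  \chi_j\psi=(R\chi_{j+1})\bigl((z-i)\chi_j+[H,\chi_j]\bigr)\chi_{j+1}\psi
\]
with $j=0$ and then $j=1$.
\end{proof}

Given stationary coefficients, compose them with an independent $g$ distributed by Haar measure on a fundamental domain for $\Gamma\backslash\mathrm{Aut}(\bbD)$. The new law is invariant under all of $\mathrm{Aut}(\bbD)$, and $H$ changes only by a unitary equivalence. So in proving Theorem \ref{T1.1} we may assume this full invariance. Let $1_p$ be the indicator of the ball of radius $2$ about $p$.

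\begin{theorem} \label{T2.2}
Suppose the law of the coefficients is $\mathrm{Aut}(\bbD)$-invariant. For each bounded interval $I$ there are $C,c>0$ such that, for $0<\eta\le1$ and all $p,q$,
\begin{equation}\label{2.1}
  \bbE\int_I\|1_pG(E+i\eta)1_q\|^{1/2}\,dE\le Ce^{-c\,d(p,q)}
\end{equation}
\end{theorem}

\begin{proof}
Put $d=d(p,q)$, and let $\mathcal M_d$ be the operator of averaging over circles of radius $d$. Its norm on $L^2(d\sigma)$ is the value of the spherical function at the bottom of the spectrum, so $\|\mathcal M_d\|\le C(1+d)e^{-d/2}$. The same bound holds for functions with values in a Hilbert space.

For an interval $S$, define
\[
  a_S(p)=1_S(H)(H^2+1)^{-1}1_p,\quad n_S(p)=\|a_S(p)\|_2,\quad Y_S(p)=\frac{a_S(p)a_S(p)^*}{n_S(p)}
\]
with $Y_S(p)=0$ if $n_S(p)=0$. Then $\|Y_S(p)\|_2\le n_S(p)$. We claim that
\begin{equation}\label{2.2}
  \bbE\Tr\bigl(Y_S(p)Y_S(q)\bigr)\le\|\mathcal M_d\|\;\bbE\,n_S(p)^2
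\end{equation}
This is a mass transport argument, as in \cite{BeSch}. Let $b$ be the area of a ball of radius $2$, so that $\int1_o\,d\sigma(o)=b$. Put $y_o(p)=Y_S(p)1_o$ and
\[
  k(p,o)=\bbE\jap{y_o(p),(\mathcal M_dy_o)(p)}_2
\]
By invariance, $k(p,o)$ depends only on $d(p,o)$, and the left side of \eqref{2.2} depends only on $d$. Hence
\begin{align*}
  b\,\bbE\Tr\bigl(Y_S(p)Y_S(q)\bigr)&=\int k(p,o)\,d\sigma(o)=\int k(p,o)\,d\sigma(p)\\
  &\le\|\mathcal M_d\|\;\bbE\int\|y_o(p)\|_2^2\,d\sigma(p)
\end{align*}
The first line with $d=0$ shows that the last expectation equals $b\,\bbE\|Y_S(p)\|_2^2$. This also gives absolute convergence of the integrals, and proves \eqref{2.2}.

Now consider the measure
\[
  \nu(S)=1_p(H^2+1)^{-2}1_S(H)1_q=a_S(p)^*a_S(q)
\]
with values in the Hilbert--Schmidt operators. We have
\[
  \|\nu(S)\|_2^2=n_S(p)\,n_S(q)\Tr\bigl(Y_S(p)Y_S(q)\bigr)
\]
If $S$ runs through a partition of $\bbR$, then $\sum_Sn_S(p)^2\le C$ by Lemma \ref{L2.1}(a). So \eqref{2.2} and the Schwarz inequality give $\bbE\sum_S\|\nu(S)\|_2\le C\|\mathcal M_d\|^{1/2}$. By monotone convergence along dyadic partitions, the total variation $|\nu|$ obeys
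\begin{equation}\label{2.3}
  \bbE|\nu|\le C\|\mathcal M_d\|^{1/2}
\end{equation}

Kolmogorov's inequality for Stieltjes transforms says that, uniformly in $\eta>0$,
\begin{equation}\label{2.4}
  \int_I\Bigl\|\int\frac{d\nu(t)}{t-E-i\eta}\Bigr\|_2^{1/2}dE\le C|\nu|^{1/2}
\end{equation}
(The version for Hilbert space valued measures follows from the scalar one by pairing with a Gaussian random functional and taking expectations.) By partial fractions,
\[
  G(z)=(z^2+1)^2(H^2+1)^{-2}G(z)+\sum_{\pm}\sum_{j=1}^2c_{\pm,j}(z)\,G(\pm i)^j
\]
with polynomials $c_{\pm,j}$. The first term is controlled by \eqref{2.3} and \eqref{2.4}. The others obey the Combes--Thomas bound $\|1_pG(\pm i)^j1_q\|\le Ce^{-cd}$, which follows from $e^{ch}He^{-ch}=H-c[H,h]$ with $h=\min(d(\cdot,p),d)$ and $c$ small.
\end{proof}

\section{The Transmission Formula} \label{s3}

This section is deterministic. Fix distinct points $x,y\in\bbD$. A \emph{two-valued spinor} is a $\bbC^2$-valued function on the Riemann surface of $\sqrt{(\zeta-x)(\zeta-y)}$ over $\bbD\setminus\{x,y\}$ which changes sign between the sheets. On a simply connected set avoiding $x$ and $y$, and also outside a ball containing both, a choice of sheet makes it an ordinary spinor.

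Let $\calH'$ be the space of two-valued spinors which are square integrable for $\lambda\,d^2\zeta$. Let $H_{\min}$ be the closure of \eqref{1.2} on the smooth ones with compact support in $\bbD\setminus\{x,y\}$, and let $H_{\max}=H_{\min}^*$. Both commute with $\Theta$.

\begin{lemma} \label{L3.1}
There is a linear map $(\alpha_x,\alpha_y,\beta_x,\beta_y)$ of $\dom H_{\max}$ onto $\bbC^4$ such that
\begin{multline}\label{3.1}
  -i\bigl(\jap{\xi,H_{\max}\psi}-\jap{H_{\max}\xi,\psi}\bigr)\\
  =\sum_{p=x,y}\Bigl(\overline{\alpha_p(\xi)}\,\alpha_p(\psi)-\overline{\beta_p(\xi)}\,\beta_p(\psi)\Bigr)
\end{multline}
and
\begin{equation}\label{3.2}
  \alpha_p(\Theta\psi)=-i\,\overline{\beta_p(\psi)},\qquad\beta_p(\Theta\psi)=i\,\overline{\alpha_p(\psi)}
\end{equation}
The numbers $\alpha_p(\psi)$ and $\beta_p(\psi)$ depend only on $\psi$ near $p$. For every ball $B$, multiplication by $1_B$ is compact from $\dom H_{\max}$, with the graph norm, to $\calH'$.
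\end{lemma}

\begin{proof}
Translate the coordinate so that the puncture is at $0$, and write $\zeta=re^{i\theta}$. For $\psi\in\dom H_{\max}$, the functions $\varphi_1=\zeta^{1/2}\psi_1$ and $\varphi_2=\overline{\zeta^{1/2}}\psi_2$ are single-valued. We discuss $\varphi=\varphi_1$; the same applies to $\bar\varphi_2$.

Both $\varphi$ and $g=\bar\partial\varphi$, computed away from $0$, are square integrable near $0$ for $dr\,d\theta$, and so also for $d^2\zeta$. Cutting off a test function at radius $\delta$ produces an error $O(\|\varphi\|_{L^2(|\zeta|<\delta)})$, so $\bar\partial\varphi=g$ holds across $0$. Thus $\varphi\in H^1$ near $0$, with norm bounded by the graph norm of $\psi$. Since $H^1$ embeds compactly in $L^6$ and $1/r\in L^{3/2}$, the compactness claim follows.

The mean of $\varphi$ over the circle of radius $r$ has as its derivative the mean of $2e^{-i\theta}g$, so it converges as $r\downarrow0$. Call the limits for $\varphi_1$ and $\varphi_2$ respectively $a$ and $b$. The deviation $\varphi^\perp$ from the mean obeys
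\[
  \iint|\varphi^\perp|^2\,d\theta\,\frac{dr}{r}\le\int|\nabla\varphi|^2\,d^2\zeta<\infty
\]
Hence, given $\xi$ and $\psi$, there are radii $r_n\downarrow0$ along which all four functions converge in $L^2(d\theta)$ to the corresponding constants.

The \emph{current}
\begin{equation}\label{3.3}
  j(\xi,\psi)=\bar\xi_2\psi_1\,d\zeta+\bar\xi_1\psi_2\,d\bar\zeta
\end{equation}
satisfies $dj=-i(\bar\xi\cdot H\psi-\overline{H\xi}\cdot\psi)\lambda\,d^2\zeta$. Apply Stokes' theorem outside small circles about $x$ and $y$. There is no contribution from infinity, as one sees with cutoffs whose Lipschitz constants tend to zero. If $a',b'$ are the constants for $\xi$, each puncture contributes $-2\pi i(\bar b'a-\bar a'b)$. This is \eqref{3.1} with $\alpha=\sqrt\pi(a+ib)$ and $\beta=\sqrt\pi(a-ib)$.

The map $\Theta$ sends $(a,b)$ to $(\bar b,-\bar a)$, which gives \eqref{3.2}. Cutoffs of $(\zeta^{-1/2},0)$ and $(0,\overline{\zeta^{-1/2}})$ lie in $\dom H_{\max}$, so the boundary map is onto.
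\end{proof}

We think of $\alpha_p$ and $\beta_p$ as the amplitudes entering and leaving $\bbD$ at $p$. By \eqref{3.1}, they are continuous in the graph norm and their common kernel is $\dom H_{\min}$.

For $z\in\bbC_+$, the spaces $\ker(H_{\max}-z)$ and $\ker(H_{\max}-\bar z)$ therefore have total dimension $4$, by von Neumann's decomposition. The form \eqref{3.1} is positive definite on the first and negative definite on the second. So $(\alpha_x,\alpha_y)$ is injective on the first, $(\beta_x,\beta_y)$ is injective on the second, and each has dimension $2$. Thus there is a unique $\Psi_z$ with
\[
  H_{\max}\Psi_z=z\Psi_z,\qquad\alpha_x(\Psi_z)=1,\qquad\alpha_y(\Psi_z)=0
\]
We call $\tau(z)=\beta_y(\Psi_z)$ the \emph{transmission amplitude}.

\begin{theorem}[Transmission Formula] \label{T3.2}
For $z,z'\in\bbC_+$,
\begin{equation}\label{3.4}
  \jap{\Psi_{z'},\Psi_z}=i\,\frac{1-\overline{\tau(z')}\,\tau(z)}{z-\bar z'}
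\end{equation}
In particular,
\begin{equation}\label{3.5}
  |\tau(z)|^2+2\eta\|\Psi_z\|^2=1
\end{equation}
\end{theorem}

\begin{proof}
Take $\xi=\Theta\Psi_z$ and $\psi=\Psi_z$ in \eqref{3.1}. The left side vanishes, since $H_{\max}\xi=\bar z\xi$. By \eqref{3.2}, the right side is $2i\sum_p\alpha_p(\Psi_z)\beta_p(\Psi_z)=2i\beta_x(\Psi_z)$. So the reflected amplitude $\beta_x(\Psi_z)$ is zero. Now take $\xi=\Psi_{z'}$.
\end{proof}

We need two further estimates. First, let $h\ge0$ be bounded and Lipschitz, with $h=0$ near $x$ and $h=1$ near $y$. Taking $\xi=h\Psi_z$ and $\psi=\Psi_z$ in \eqref{3.1} gives
\[
  2\eta\jap{h\Psi_z,\Psi_z}+i\jap{[H,h]\Psi_z,\Psi_z}=-|\tau(z)|^2
\]
and therefore
\begin{equation}\label{3.6}
  |\tau(z)|^2\le|\jap{[H,h]\Psi_z,\Psi_z}|
\end{equation}

Second, if $q$ is at distance more than $3$ from $x$ and $y$, and $0<\eta\le1$, then
\begin{equation}\label{3.7}
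  \int_I\|1_q\Psi_{E+i\eta}\|^2\,dE\le C
\end{equation}
with $C$ independent of $x,y,q$ and $\eta$. To see this, let $e_z(t)=e^{izt}$. These functions have dense span in $L^2(0,\infty)$, and $\jap{e_{z'},e_z}=i/(z-\bar z')$. By \eqref{3.4},
\[
  \Bigl\|\sum c_k\Psi_{z_k}\Bigr\|^2=\Bigl\|\sum c_ke_{z_k}\Bigr\|^2-\Bigl\|\sum c_k\tau(z_k)e_{z_k}\Bigr\|^2
\]
so $e_z\mapsto\Psi_z$ extends to a contraction. If $M$ is Hilbert--Schmidt, it follows that $M\Psi_z=\int_0^\infty e^{izt}k(t)\,dt$ for a vector-valued $k$ with $\int\|k\|^2dt\le\|M\|_2^2$. By Plancherel's theorem, $\int_\bbR\|M\Psi_{E+i\eta}\|^2dE\le2\pi\|M\|_2^2$. Now \eqref{3.7} follows from Lemma \ref{L2.1}(b).

\section{Extended States} \label{s4}

In this section, we prove Theorem \ref{T1.1}. Fix a bounded interval $I$. We first show that transmission is perfect off $\Sigma_\ac$.

\begin{lemma} \label{L4.1}
For any coefficients and any $x\ne y$, we have $|\tau(E+i\eta)|\to1$ in measure on $I\setminus\Sigma_\ac$ as $\eta\downarrow0$.
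\end{lemma}

\begin{proof}
By \eqref{3.5}, we must show that $\eta\|\Psi_z\|^2\to0$ in measure. Take $\chi\in C_c^\infty(\bbD)$ equal to $1$ on a ball which contains the balls of radius $10$ about $x$ and $y$. Take a ball $B$ containing its support.

For fixed $E$, the vectors $\sqrt\eta\,\Psi_{E+i\eta}$ are bounded in the graph norm, and their amplitudes $\alpha_p,\beta_p$ tend to zero. So every weak limit point lies in $\ker(H_{\min}-E)$. A symmetric operator on a separable space has at most countably many eigenvalues. For all other $E$, the vectors tend weakly to zero, and Lemma \ref{L3.1} gives $\eta\|\chi\Psi_z\|^2\to0$.

The remainder $(1-\chi)\Psi_z$ is an ordinary spinor. It equals $G(z)f_z$, where $f_z=-[H,\chi]\Psi_z$. Thus
\[
  \eta\|(1-\chi)\Psi_z\|^2=\jap{f_z,\Ima G(z)f_z}\le\|1_B\Ima G(z)1_B\|\,\|f_z\|^2
\]
By \eqref{3.7}, $\int_I\|f_z\|^2dE$ is bounded as $\eta\downarrow0$. Moreover,
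\[
  \|1_B\Ima G(z)1_B\|\le\eta+\int_{|t-E|<1}\frac{\eta\,d\mu_B(t)}{(t-E)^2+\eta^2}
\]
which tends to zero for a.e.\ $E\notin\Sigma_\ac$, by Fatou's theorem. So the product tends to zero in measure on $I\setminus\Sigma_\ac$.
\end{proof}

We now show that $\tau$ is small when $x$ and $y$ are far apart. Parametrize a geodesic $\ell$ by arc length, and let $\ell_t$ be the perpendicular geodesic through $\ell(t)$. For an integer $L\ge10$, take $x=\ell(-L-10)$ and $y=\ell(L+10)$. Let $h_t$ be a $1$-Lipschitz function with values in $[0,1]$ which changes from $0$ to $1$ across the $1$-neighborhood of $\ell_t$, in the direction of $\ell$. Let $Q_t$ be the set of points of $\ell_t$ at integer distance from $\ell$. The balls of radius $2$ about these points cover that neighborhood.

The function $\chi=h_{-L}-h_L$ is supported in a simply connected region avoiding $x$ and $y$. So $\chi\Psi_z$ is an ordinary spinor, and
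\[
  \chi\Psi_z=G(z)[H,\chi]\Psi_z
\]
where $G$ is the resolvent \emph{without} fluxes. For $p\in Q_0$ we have $1_p\chi=1_p$. Writing $Q=Q_{-L}\cup Q_L$ and using \eqref{3.6} with $h=h_0$, we get
\[
  |\tau(z)|\le C\sum_{p\in Q_0}\|1_p\Psi_z\|\le C\sum_{p\in Q_0}\sum_{q\in Q}\|1_pG(z)1_q\|\,\|1_q\Psi_z\|
\]
Take fourth roots, integrate over $E\in I$, and use the Schwarz inequality and \eqref{3.7}. This gives
\begin{equation}\label{4.1}
  \int_I|\tau|^{1/4}\,dE\le C\sum_{p\in Q_0}\sum_{q\in Q}\Bigl(\int_I\|1_pG(E+i\eta)1_q\|^{1/2}\,dE\Bigr)^{1/2}
\end{equation}
with $C$ independent of $L$ and $\eta\le1$. Call the right side $S_{L,\eta}$.

If $p\in Q_0$ and $q\in Q$ are at signed distances $m$ and $n$ from $\ell$, then
\begin{align*}
  \cosh d(p,q)&=\cosh L\cosh m\cosh n-\sinh m\sinh n\\
  &\ge(\cosh L-1)\cosh m\cosh n
\end{align*}
so $d(p,q)\ge L+|m|+|n|-C$. Theorem \ref{T2.2} therefore gives $\bbE S_{L,\eta}\le Ce^{-cL}$, uniformly in $\eta$. On the other hand, by Lemma \ref{L4.1} and \eqref{4.1},
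\[
  |I\setminus\Sigma_\ac|\le\liminf_{k\to\infty}S_{L,1/k}
\]
By Fatou's lemma, the right side has expectation at most $Ce^{-cL}$. Since $L$ is arbitrary, $|I\setminus\Sigma_\ac|=0$ almost surely. This proves Theorem \ref{T1.1}.

\section{Periodic Operators} \label{s5}

In this section, we prove Theorem \ref{T1.2}. By periodicity, each $\mu_B$ is bounded by a multiple of $\mu=\mu_F$. Given Theorem \ref{T1.1}, it is therefore enough to prove that $\mu(I)\le C|I|$ for all intervals $I$ in a bounded set. Suppose not. Then there are intervals $I_k$, shrinking to a point $E$, with
\[
  \varepsilon_k=|I_k|/\mu(I_k)\to0
\]
We will construct a vector-valued solution at energy $E$ whose current has a periodic primitive, and then show that no such solution exists.

Let $U_\gamma$ be the unitary \eqref{1.3} with $g=\gamma^{-1}$. It is defined up to sign, and commutes with $H$ and $\Theta$. Call an operator-valued function or form $Y$ on $\bbD$ \emph{covariant} if $\gamma^*Y=U_\gamma YU_\gamma^*$ for all $\gamma\in\Gamma$. The proof has five steps.

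\smallskip
(1) \emph{A Poincar\'e inequality.} For covariant $Y$,
\[
  \int_F\|Y(\zeta)\|_2^2\,d\sigma=\int_\bbD\|Y(\zeta)1_F\|_2^2\,d\sigma
\]
So $Y\mapsto Y(\cdot)1_F$ identifies covariant functions with arbitrary square integrable functions from $\bbD$ to the Hilbert--Schmidt operators $L^2(F;\bbC^2)\to\calH$. The identification commutes with differentiation. The spectrum of the hyperbolic Laplacian starts at $1/4$. Hence, with $\nabla$ the Euclidean gradient, every covariant $Y$ in $H^1_{\mathrm{loc}}$ obeys
\begin{equation}\label{5.1}
  \int_F\|Y\|_2^2\,d\sigma\le4\int_F\|\nabla Y\|_2^2\,d^2\zeta
\end{equation}

\smallskip
(2) \emph{Approximate solutions.} We drop the index $k$ for now. Put $P=1_I(H)$, and define $v_1(\zeta),v_2(\zeta)\in\Ran P$ by
\[
  \jap{v_a(\zeta),f}=\mu(I)^{-1/2}(Pf)_a(\zeta),\qquad f\in\calH
\]
Directly from the definitions,
\begin{gather}
  \int_F\bigl(\|v_1\|^2+\|v_2\|^2\bigr)\lambda\,d^2\zeta=1,\qquad\Theta v_1=-v_2,\qquad\Theta v_2=v_1\label{5.2}\\
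  2\bar\partial v_2=\lambda(H-V(\zeta))v_1,\qquad2\partial v_1=-\lambda(H-V(\zeta))v_2\label{5.3}
\end{gather}
In \eqref{5.3}, $H$ acts on the values of $v_a$, in $\Ran P$, where it is bounded uniformly in $k$. By periodicity and interior elliptic regularity, $v_a$ and each of its derivatives are locally bounded, uniformly in $k$. The operator-valued form
\begin{equation}\label{5.4}
  J=v_2v_1^*\,d\zeta+v_1v_2^*\,d\bar\zeta
\end{equation}
has matrix elements $\jap{f,Jf'}=j(\psi,\psi')$, where $\psi=\mu(I)^{-1/2}Pf$ and similarly for $\psi'$. It is self-adjoint and covariant, and $\Theta J\Theta^{-1}=-J$.

\smallskip
(3) \emph{The current is almost exact.} By \eqref{5.1}, there is a unique covariant $A$ minimizing $\int_F\|J-dA\|_2^2\,d^2\zeta$. Uniqueness gives $A^*=A$ and $\Theta A\Theta^{-1}=-A$. Since $\Delta A=\operatorname{div}J$, interior regularity and \eqref{5.1} show that $A$ and its derivatives are locally bounded in Hilbert--Schmidt norm, uniformly in $k$. We claim that, for every real test $1$-form $b$,
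\begin{equation}\label{5.5}
  \Bigl\|\int_\bbD(J-dA)\cdot b\;d^2\zeta\Bigr\|\le C_b\,\varepsilon_k
\end{equation}

Let $f,f'$ be unit vectors, with $f'$ of compact support. By step (1), $d\jap{f,Af'}$ is the orthogonal projection of $j(\psi,\psi')$ onto the differentials of functions in the hyperbolic Sobolev space $H^1$. That space is the Euclidean $H^1_0(\bbD)$.

The projection of $b$ is $dh$, where $\Delta h=\operatorname{div}b$ and $h=0$ on the unit circle. This $h$ is smooth on the closed disc. The form $b-dh$ is divergence free, so it equals $*dg$ with $g$ smooth on the closed disc. In particular, $g$ is bounded and Lipschitz. The matrix element of the operator in \eqref{5.5} is, up to sign,
\[
  \int_\bbD dg\wedge j(\psi,\psi')=-i\jap{\psi,[H,g]\psi'}
\]
Subtracting the midpoint of $I$ from $H$ shows that $\|P[H,g]P\|\le|I|\,\|g\|_\infty$. This proves \eqref{5.5} with $C_b=\|g\|_\infty$.

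\smallskip
(4) \emph{Passing to the limit.} Let $\calK$ be an ultrapower of $\calH$. Its vectors are bounded sequences indexed by $k$, modulo null sequences, and inner products are limits along a fixed free ultrafilter. The sequences $v_a,A,U_\gamma,\Theta$ define objects on $\calK$, for which we keep the same letters. The uniform derivative bounds show that $v_a$ and $A$ are smooth, and that the limit commutes with derivatives and with integrals over compact sets. Bounds on Hilbert--Schmidt norms pass to the limit. So do \eqref{5.2}, covariance and the symmetries of $A$. With the real function $u=\lambda(E-V)/2$, \eqref{5.3} and \eqref{5.5} become
\begin{equation}\label{5.6}
  \bar\partial v_2=uv_1,\qquad\partial v_1=-uv_2,\qquad\partial A=v_2v_1^*,\qquad\bar\partial A=v_1v_2^*
\end{equation}

Inequality \eqref{5.1} also holds on $\calK$. Indeed, by a $\Gamma$-invariant partition of unity, finite sums of functions
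\[
  \sum_\gamma\chi(\gamma^{-1}\zeta)\,U_\gamma BU_\gamma^*,\qquad\chi\in C_c^\infty(\bbD),\quad\rank B=1
\]
are dense among covariant $H^1_{\mathrm{loc}}$ functions. Such a sum lifts to a sequence of covariant functions on $\calH$. Both sides of \eqref{5.1} involve only finitely many $\gamma$, so they converge along the ultrafilter.

\smallskip
(5) \emph{The Willmore formula.} For $t>0$, put $R=(A-it)^{-1}$ and $m=\jap{v_1,Rv_1}$. Since $R\Theta=-\Theta R$, \eqref{5.2} gives $\jap{v_2,Rv_2}=-\bar m$. By \eqref{5.6},
\begin{align*}
  \bar\partial\jap{v_1,Rv_2}&=-u\jap{v_2,Rv_2}+u\jap{v_1,Rv_1}-\jap{v_1,Rv_1}\jap{v_2,Rv_2}\\
  &=|u+m|^2-u^2
\end{align*}
The form $\jap{v_1,Rv_2}\,d\zeta$ is the $(1,0)$ part of $\Tr(RJ)$, so it descends to the closed surface $\Gamma\backslash\bbD$. By Stokes' theorem,
\begin{equation}\label{5.7}
  \int_F|u+m|^2\,d^2\zeta=\int_Fu^2\,d^2\zeta
\end{equation}

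Now let $Y_t=AR=1+itR$. We have $\Ima m=t\|Rv_1\|^2=t\|Rv_2\|^2$, and $R$ is normal. Hence $\|\partial Y_t\|_2=\|\bar\partial Y_t\|_2=\Ima m$, and \eqref{5.7} gives
\begin{equation}\label{5.8}
  \int_F\|\nabla Y_t\|_2^2\,d^2\zeta=4\int_F(\Ima m)^2\,d^2\zeta\le4\int_Fu^2\,d^2\zeta
\end{equation}
for every $t$. As $t\downarrow0$, $\|Y_t\|_2^2$ increases to $\rank A$. By \eqref{5.1} and \eqref{5.8}, $\rank A$ is integrable over $F$. So $Y_t$ converges in $L^2_{\mathrm{loc}}$ to the projection $\Pi(\zeta)$ onto $\Ran A(\zeta)$.

At a point where $A$ has finite rank, $\Ima m$ tends to $0$ if $v_1\perp\ker A$, and to $\infty$ otherwise. By \eqref{5.8} and Fatou's lemma, the second case occurs only on a null set. Thus $\nabla Y_t$ is bounded in $L^2(F)$ and tends to zero almost everywhere, hence weakly. So $\nabla\Pi=0$ on $\bbD$, and \eqref{5.1} gives $\Pi=0$. Then $A=0$ and $v_2v_1^*=0$. Since $\|v_1\|=\|v_2\|$, both vanish, contrary to \eqref{5.2}. This proves Theorem \ref{T1.2}.

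\begin{remark}
When $\calK=\bbC^2$, \eqref{5.6} is the spinor Weierstrass representation of a surface $A$ in $\bbR^3$, and $\int u^2$ is a multiple of its Willmore energy. Then \eqref{5.7} expresses the M\"obius invariance of that energy (compare Taimanov~\cite{Tai}), and \eqref{5.8} is the bound on spherical area used by Li and Yau~\cite{LY}. Finite-dimensional spaces of solutions are studied in \cite{FLPP}.
\end{remark}

\section{Anderson Model on the Hyperbolic Plane} \label{s6}

It remains to prove Theorem \ref{T1.3}. We combine Theorem \ref{T1.1} with two familiar ideas: the instability of embedded eigenvalues~\cite{AHS} and spectral averaging~\cite{CH, SW}. We will use that a nonzero solution of $H\psi=E\psi$ on a connected open set has isolated zeros, for any bounded potential. This is Carleman's similarity principle \cite[Section 2]{FHS}, applied to $(\psi_1,\bar\psi_2)$.

For a relatively compact open set $B$, let $K_B(z)=1_BG(z)1_B$ on $L^2(B;\bbC^2)$. For a.e.\ $E$, it converges in norm as $\eta\downarrow0$ to a compact operator $K_B(E)$. Indeed, the contribution of a bounded spectral interval is the Stieltjes transform of a positive operator-valued measure of finite trace, and so has Hilbert--Schmidt limits a.e.\ \cite[Section 6.1]{Yaf}. The remaining part is compact and analytic across the interior of that interval. Write $K=K_F(E)$. Then $\Ima K\ge0$ and $\Theta K\Theta^{-1}=K^*$.

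Almost surely, $\Ima K\ne0$ for a.e.\ $E$. To see this, note that by Theorem \ref{T1.1} we have $\Ima K_B(E)\ne0$ for some ball $B\supset F$. The range of $\Ima K_B(E)$ consists of solutions of $H\psi=E\psi$ in $B$, since $(H-E)\Ima G(z)=\eta\Rea G(z)$. If $\Ima K$ were zero, positivity would make all these solutions vanish on $F$, and therefore on $B$.

\begin{lemma} \label{L6.1}
Fix $E$. The event that $K$ exists, $\Ima K\ne0$, and $K$ has a nonzero real eigenvalue has probability zero.
\end{lemma}

\begin{proof}
For a closed disc $\Delta\subset\bbC\setminus\{0\}$ with rational center and radius, let $\calB_\Delta$ be the part of this event on which the spectrum of $K$ in $\Delta$ is a single real interior point. These sets cover the event. A subset of $\bbR$ has only countably many isolated points. So, by Fubini's theorem, almost every $\omega\in\calB_\Delta$ has the following property: for each $n$, there are nonzero $t_k\to0$ such that adding $t_k$ to the coefficient of $f_n$ in the cell $F$ gives another point of $\calB_\Delta$. We show that no such $\omega$ exists.

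Let $-1/\kappa$ be the eigenvalue in $\Delta$, and $N=\ker(1+\kappa K)$. Since $\Ima K\ge0$,
\begin{equation}\label{6.1}
  \jap{g,Kg}\in\bbR\quad\Longrightarrow\quad(\Ima K)g=0\ \text{ and }\ K^*g=Kg
\end{equation}
This applies to $g\in N$. Hence $N$ reduces $K$, is $\Theta$-invariant, and is orthogonal to $\Ran\Ima K$. As $1+\kappa K$ is invertible on $N^\perp$, we can fix a nonzero $\psi\in N^\perp$ with $(1+\kappa K)\psi\in\Ran\Ima K$.

Fix $n$ and a nonzero $\varphi\in N$. The perturbed operators $(1+t_kKf_n)^{-1}K$ converge to $K$ in norm. Their eigenvalues $-1/\kappa_k$ in $\Delta$ are real, so the argument just given shows that their Riesz projections for $\Delta$ project onto eigenspaces. These projections converge. Thus $\kappa_k\to\kappa$, and there are eigenvectors $\varphi_k\to\varphi$. The eigenvalue equation reads
\[
  \varphi_k=-Kg_k,\qquad g_k=(\kappa_k+t_kf_n)\varphi_k
\]
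The number $\jap{g_k,Kg_k}=-\jap{g_k,\varphi_k}$ is real, so \eqref{6.1} applies to $g_k$. For any $\xi$ with $(1+\kappa K)\xi\in\Ran\Ima K$, we get
\[
  0=\jap{(1+\kappa K)\xi,g_k}=\jap{\xi,g_k-\kappa\varphi_k}=\jap{\xi,(\kappa_k-\kappa+t_kf_n)\varphi_k}
\]
Taking $\xi=\varphi$ shows that $\kappa_k-\kappa=O(t_k)$. Taking $\xi=\psi$, dividing by $t_k$ and using $\psi\perp\varphi$, we find $\jap{\psi,f_n\varphi}=0$.

This holds for all $n$, so $\psi(\zeta)\perp\varphi(\zeta)$ in $\bbC^2$ for a.e.\ $\zeta\in F$. The same is true with $\Theta\varphi$ in place of $\varphi$. But $\varphi$ solves $(H+\kappa)\varphi=E\varphi$ in $F$, so it is nonzero almost everywhere. Wherever it is nonzero, $\varphi(\zeta)$ and $\Theta\varphi(\zeta)$ span $\bbC^2$. Hence $\psi=0$, a contradiction.
\end{proof}

By Lemma \ref{L6.1} and Fubini's theorem, there is almost surely a Lebesgue null set $S$ such that, for $E\notin S$, $K$ exists and $1+tK$ is invertible for all real $t$. For such $E$ and every $t$,
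\[
  1_F(H+t1_F-z)^{-1}1_F=(1+tK_F(z))^{-1}K_F(z)
\]
stays bounded as $\eta\downarrow0$. So, for vectors supported in $F$, the singular parts of the spectral measures of $H+t1_F$ are carried by $S$.

Spectral averaging \cite[Section 4]{CH} says that, for any null set $S$, we have $1_S(H+t1_F)1_F=0$ for a.e.\ $t$. Hence those singular parts vanish for a.e.\ $t$. The coefficient of $f_0=1_F$ has an absolutely continuous law and is independent of the others. It follows that, almost surely, $L^2(F;\bbC^2)$ lies in the a.c.\ subspace of $H$. The same holds for each of the countably many cells $\gamma F$, and together these subspaces span $\calH$. The spectrum is $\bbR$ by Theorem \ref{T1.1}, so Theorem \ref{T1.3} is proved.

\end{document}
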